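# Non-uniqueness for the infinity Poisson equation with a smooth nonnegative source

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Dirichlet problem for the infinity Poisson equation is known to have a unique viscosity solution when the source is identically zero or has a strict sign. The case of a nonnegative source was left open by Peres, Schramm, Sheffield and Wilson and by Lu and Wang. We answer it in the negative. In every bounded domain of $\mathbb R^n$, $n\ge3$, there is a $C^\infty$ source, positive except at one point, for which the problem with zero boundary values has a continuum of solutions. This holds for both the normalized and the non-normalized infinity Laplacian.

## 1. Introduction

Write $\Delta_\infty u=\langle D^2u\,\nabla u,\nabla u\rangle$. Fix $\gamma\in[0,2]$ and put
$$Lu=|\nabla u|^{-\gamma}\Delta_\infty u .$$
The case $\gamma=0$ is Aronsson's operator, and $\gamma=2$ is the normalized operator of tug-of-war. In a bounded domain $\Omega\subset\mathbb R^n$ we consider viscosity solutions of
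$$Lu=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega. \tag{1.1}$$

### Previous results

- For $f\equiv0$, uniqueness is Jensen's theorem [J].
- For $f\in C(\overline\Omega)$ with $\min f>0$ or $\max f<0$, existence, uniqueness and comparison hold. For $\gamma=2$ this is due to Peres, Schramm, Sheffield and Wilson [PSSW], with PDE proofs in [LW2, AS]. For $\gamma=0$ it is due to Lu and Wang [LW1].
- If $f$ changes sign, uniqueness can fail [PSSW, LW1].
- For $\gamma=2$, Armstrong and Smart [AS] proved uniqueness for the source $f+c$ for all but countably many constants $c$. They also proved that their finite difference version of (1.1) has a unique solution for every $f\ge0$.
- For $\Delta_\infty u=\lambda(x)u_+^q$ with $\lambda\geq 0$ and $0<q<3$, Chen and Jiang [CJ] recently proved comparison under the extra assumption that the two functions are already ordered on $\{\lambda=0\}$.

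Whether $f\ge0$ implies uniqueness in (1.1) has remained open; see Parviainen [P, §7, Problem (1)] and Fejne [F].

### New results

**Theorem 1.** *Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be a bounded domain, and let $x_0\in\Omega$ and $0<\alpha<\beta$. There is $f\in C^\infty(\mathbb R^n)$ with*
$$f(x_0)=0,\qquad f>0\ \text{ in }\mathbb R^n\setminus\{x_0\},$$
*that has the following property. For every $g\in C(\partial\Omega)$ and every $c$ with*
$$\max g-\beta\le c\le\min g-\alpha,$$
*problem (1.1) has a viscosity solution $u\in C(\overline\Omega)$ with $u(x_0)=c$.*

In particular, for any given continuous boundary data there is a smooth $f\geq0$ for which (1.1) has a continuum of solutions. The hypothesis $\min f>0$ in the known uniqueness theorems cannot be relaxed even at one point. The construction needs a third dimension, and we do not decide the case $n=2$.

The next result shows that, even among strictly positive sources, the solution is not a uniformly continuous function of $f$ in any $C^k$ norm.

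**Corollary 2.** *Let $\gamma\in\{0,2\}$ and $g=0$. There are two sequences of smooth, strictly positive sources, both converging in $C^\infty(\overline\Omega)$ to the $f$ constructed for Theorem 1, whose unique solutions satisfy $u_j(x_0)\le-\beta$ and $\tilde u_j(x_0)\ge-\alpha$.*

The construction also shows that the extra assumption in [CJ] cannot be dropped for general weights.

**Corollary 3.** *Let $n,\Omega,x_0$ be as above and let $q>0$. There is $\lambda\in C^\infty(\mathbb R^n)$, positive except at $x_0$, such that $Lu=\lambda(x)u^q$ has a continuum of positive solutions with the same constant boundary value.*

### The method

We start from the device of Lindqvist and Lukkari [LL], who build on [J] and [JLM]. For an increasing function $G$,
$$\Delta_\infty G(W)=G'(W)^3\Big(\Delta_\infty W+\frac{G''(W)}{G'(W)}\,|\nabla W|^4\Big). \tag{1.2}$$
Where $|\nabla W|$ is bounded below, a suitable choice of $G''/G'$ therefore gives a strict inequality, with a margin that can absorb other terms. In [LL] the margin absorbs the variable exponent and yields a comparison principle.

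We use such a margin at every scale around a critical point, in order to violate comparison. First it allows us to build a strict subsolution $V_0$ whose gradient, outside a thin horn, is never parallel to the gradient of a much larger function $U_0$ (Section 3). Then it absorbs the source.

The source is the new ingredient (Section 4). It is concentrated on very thin needles parallel to $\nabla U_0$. These needles are enough to turn a small perturbation of $U_0$ into a supersolution. The gradient lines of $V_0$ cross the needles transversally, and for $n\ge3$ the needles can be staggered so that crossings are rare. As a result, a small perturbation of $V_0$ is a subsolution for the same source.

## 2. Reduction to a pair of barriers

The operator $L$ is positively homogeneous of degree $m=3-\gamma\in[1,3]$.

For $\varphi\in C^2$, put $L^\pm\varphi=L\varphi$ where $\nabla\varphi\ne0$. Where $\nabla\varphi=0$, put $L^\pm\varphi=0$ if $\gamma<2$. If $\gamma=2$, let $L^+\varphi$ and $L^-\varphi$ be the largest and smallest eigenvalues of $D^2\varphi$ at such points.

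A continuous function $u$ satisfies $Lu\ge f$ (it is a *subsolution*) if $L^+\varphi(x)\ge f(x)$ whenever $\varphi$ touches $u$ from above at $x$. It satisfies $Lu\le f$ (it is a *supersolution*) if $L^-\varphi(x)\le f(x)$ whenever $\varphi$ touches $u$ from below at $x$. These are the standard definitions.

We often use the following observation. If $u\le u_1$ near $x$, with equality at $x$, then a test function touching $u$ from below at $x$ also touches $u_1$ from below. So the supersolution condition for $u$ at $x$ follows from that for $u_1$. The symmetric statement holds for subsolutions.

Take $x_0=0$ and write $r=|x|$. Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$, is supported in $(-2,2)$, and is nonincreasing on $[0,\infty)$.

Sections 3–5 prove the following.

**Proposition 4.** *Under the hypotheses of Theorem 1 there are $f\in C^\infty(\mathbb R^n)$ and $U,V\in C(\overline\Omega)$ such that:*

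1. *$f$ vanishes to infinite order at $0$ and is positive elsewhere;*
2. *$LU\le f$ and $LV\ge2f$ in $\Omega$;*
3. *$U(0)=V(0)=0$, and $0<V\le\min\{U,\alpha\}$ in $\overline\Omega\setminus\{0\}$;*
4. *$U\le\beta$, and $U=\beta$ outside a closed ball contained in $\Omega$.*

To pass from barriers to solutions we use Perron's method [I; CIL, §4]. We also use comparison with cones [CEG]: if $D$ is bounded and open, $w\in C(\overline D)$ satisfies $\Delta_\infty w\ge0$ in $D$, and $y\notin D$, then an inequality $w\le a+A|x-y|$ on $\partial D$ persists in $D$. In particular, a uniformly bounded family of such functions is locally uniformly Lipschitz.

**Lemma 5.** *Let $f,U,V$ be as in Proposition 4. Let $H\in C(\mathbb R)$ satisfy $1\le H\le2$, and let $g\in C(\partial\Omega)$ satisfy $\alpha\le g\le\beta$. Then $Lu=fH(u)$ has a solution $u\in C(\overline\Omega)$ with $u=g$ on $\partial\Omega$ and $V\le u\le U$. In particular, $u(0)=0$.*

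*Proof.* Let $\mathcal S$ be the set of subsolutions $w\in C(\overline\Omega)$ with $V\le w\le U$ in $\Omega$ and $w\le g$ on $\partial\Omega$. It contains $V$. Its members satisfy $\Delta_\infty w\ge0$, so $u=\sup\mathcal S$ is locally Lipschitz in $\Omega$. As a continuous supremum of subsolutions, $u$ is a subsolution.

Let $y\in\partial\Omega$ and $\varepsilon>0$. For large $A$, comparison with cones gives $u\le g(y)+\varepsilon+A|x-y|$. Also for large $A$, the function
$$\psi(x)=g(y)-\varepsilon-A|x-y|^{1/2}$$
satisfies $L\psi\ge2\sup_\Omega f$ in $\Omega$ and $\psi\le g$ on $\partial\Omega$. By properties 3 and 4 it also satisfies $\psi\le U$. Hence $\max\{V,\psi\}\in\mathcal S$. These two bounds show that $u\in C(\overline\Omega)$ and $u=g$ on $\partial\Omega$.

Suppose that $\varphi$ touches $u$ from below at $\bar x$ and that $L^-\varphi(\bar x)>f(\bar x)H(u(\bar x))$. Since $LU\le f$, we have $u(\bar x)<U(\bar x)$. Subtracting $|x-\bar x|^4$, we may assume that the touching is strict.

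The function $L^-\varphi$ is lower semicontinuous. So on a small ball about $\bar x$, and for small $\varepsilon>0$, the function $\varphi+\varepsilon$ is a subsolution, lies below $U$, and lies below $u$ near the boundary of the ball. Replacing $u$ by $\max\{u,\varphi+\varepsilon\}$ in this ball gives a larger member of $\mathcal S$, a contradiction. ∎

**Proof of Theorem 1.** Apply Lemma 5 with $H=1$ and boundary data $g-c$, and add $c$ to the solution. ∎

**Proof of Corollary 2.** We use the known comparison principle for strictly positive sources. For $f_j=f+1/j$, the function $U-\beta$ is a supersolution with zero boundary values. Hence $u_j(0)\le-\beta$.

For the second sequence, let $P=\eta(1+r+r^2)$. Choose $\eta>0$ so small that $P\le\alpha$ on $\overline\Omega$ and $P<V$ on $\overline\Omega\setminus B_{1/j}$. No test function touches $P$ from above at $0$, so $LP\ge2\eta^m$.

Choose $0<\varepsilon_j\le\min\{1/j,2\eta^m\}$ such that $\varepsilon_j\le f$ on the compact set $\{V\ge\eta\}$, and put
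$$\tilde f_j=(1-\chi(jr))f+\varepsilon_j .$$
Since $f$ vanishes to infinite order at $0$, we have $\tilde f_j\to f$ in $C^\infty$. Where $V\ge P$ we have $\tilde f_j\le2f$, and where $P>V$ we have $\tilde f_j=\varepsilon_j$. Thus $\max\{V,P\}-\alpha$ is a nonpositive subsolution for $\tilde f_j$. Hence $\tilde u_j(0)\ge-\alpha$. ∎

**Proof of Corollary 3.** Choose $A>0$ with $(1+2\beta/A)^q\le2$, and put $\lambda=A^{-q}f$. For $c\in[0,\beta-\alpha]$, apply Lemma 5 with $g=\beta-c$ and with $H(t)=A^{-q}(A+c+t)^q$ on $[0,\beta]$, extended by constants. Then $A+c+u$ solves the required equation. It equals $A+\beta$ on $\partial\Omega$ and $A+c$ at $0$. ∎

## 3. Two profiles with transversal gradients

Write $x=(x_1,x')\in\mathbb R\times\mathbb R^{n-1}$ and $s=|x'|$. Off the $x_1$-axis we use the coordinates
$$p=(x_1,s),\qquad \omega=x'/s\in S^{n-2}.$$
We identify rotation-invariant sets and functions with their sections in the *meridian half-plane* of the variable $p$. Let $\theta\in[0,\pi]$ be the angle between $x$ and the positive $x_1$-axis.

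From now on, $c$, $C$ and implied constants are positive and depend only on $n$ and on fixed auxiliary functions such as $\chi$. We write $X\asymp Y$ if $cY\le X\le CY$.

Define
$$\Phi_2(\tau)=\int_0^\tau\Big(3\int_0^t\chi\Big)^{1/3}dt,\qquad \Phi_1=\chi\Phi_2\qquad(\tau\ge0).$$
On $[0,1]$ both functions equal $(3\tau)^{4/3}/4$, the profile in Aronsson's singular solution [A]. For $\tau>0$ they are smooth and satisfy
$$(\Phi_2')^2\Phi_2''=\chi,\qquad \Phi_1'\le\Phi_2',\qquad \Phi_i/\tau+|\Phi_i'|+|\tau\Phi_i''|\le C. \tag{3.1}$$
Also $\Phi_2'\ge1$ for $\tau\ge1/2$.

For $i=1,2$ put
$$a_i(r)=(1+i\sqrt r)^{1/3},\qquad h_i=a_i(r)\,r^6\,\Phi_i(\theta/r^4),\qquad W_i=r-h_i .$$
The changes of dependent variable are
$$G_1(t)=\int_0^te^{-1/\tau}\,d\tau,\qquad G_2(t)=\int_0^te^{-1/\tau-6/\sqrt\tau}\,d\tau .$$
They are chosen so that
$$G_1''/G_1'=t^{-2},\qquad G_2''/G_2'=t^{-2}+3t^{-3/2}. \tag{3.2}$$

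In a small punctured ball $0<r<r_0$, define $U_0=G_1(W_1)$ for $x_1\ge0$ and extend it evenly in $x_1$. Define also
$$V^+=G_2(W_2),\qquad V^-(x_1,x')=V^+(-x_1,x'),\qquad V_0=\max\{V^+,V^-\}.$$
The function $U_0$ is radial for $2r^4\le\theta\le\pi-2r^4$, so it is smooth off the axis. Since $V^+$ decreases in $\theta$, we have $V_0=V^\pm$ where $\pm x_1\ge0$.

**Lemma 6.** *If $r_0$ is small, the following hold for $0<r<r_0$, with $\mathcal E(r)=e^{-1/r-6/\sqrt r}$.*

**(a)** *$U_0\asymp r^2e^{-1/r}$ and $V^\pm\asymp r^2\mathcal E$. Off the axis, $|\nabla U_0|\asymp e^{-1/r}$ and $|\nabla V^\pm|\asymp\mathcal E$.*

**(b)** *$LU_0\le0$ in the double horn $\min\{\theta,\pi-\theta\}<r^4$.*

**(c)** *$\Delta_\infty V^\pm\ge\mathcal E^3$ off the axis. Moreover, $LV^\pm\ge e^{-1/r^2}$ in the viscosity sense at every point with $\pm x_1\ge0$.*

**(d)** *If $\pm x_1\ge0$ and $\min\{\theta,\pi-\theta\}\ge r^4/2$, the sine of the angle between $\nabla U_0$ and $\nabla V^\pm$ is at least $c\,r^{3/2}$.*

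*Proof.* By symmetry it suffices to consider $G_1(W_1)$ and $G_2(W_2)$. Let $\tau=\theta/r^4$. Then $r\partial_r\tau=-4\tau$ and $r^6\tau\le\pi r^2$. So (3.1) gives, for $h=h_i$ and uniformly in $0<\theta<\pi$,
$$h=O(r^2),\quad h_r=O(r),\quad h_{rr}=O(1),\quad h_\theta=a_ir^2\Phi_i'(\tau)=O(r^2),\quad h_{r\theta}=O(r). \tag{3.3}$$
Hence $W_i=r(1+O(r))$ and $|\nabla W_i|=1+O(r)$. By l'Hôpital's rule, $G_i(t)\sim t^2G_i'(t)$ as $t\to0$. This proves (a).

For a function of $(r,\theta)$,
$$\Delta_\infty W=W_r^2W_{rr}+2r^{-2}W_rW_\theta W_{r\theta}+r^{-4}W_\theta^2W_{\theta\theta}-r^{-3}W_rW_\theta^2 .$$
By (3.3), all terms except the third are bounded when $W=W_i$. Therefore
$$\Delta_\infty W_i=-(r^{-2}+i\,r^{-3/2})\,\Phi_i'(\tau)^2\Phi_i''(\tau)+O(1).$$
Inserting this and (3.2) into (1.2), we obtain
$$\Delta_\infty U_0=G_1'(W_1)^3\big(-r^{-3/2}+O(r^{-1})\big)\qquad(0<\theta\le r^4),$$
$$\Delta_\infty V^+\ge G_2'(W_2)^3\big(r^{-3/2}-O(r^{-1})\big)\qquad(0<\theta<\pi).$$
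Together with (a), these prove (b) and (c) off the axis.

At a point $(r,0)$ of the positive axis,
$$U_0(r,x')=G_1(r)-c_r|x'|^{4/3}+o(|x'|^{4/3}),\qquad c_r>0.$$
So no $C^2$ function touches $U_0$ from below there.

At the same point, $V^+$ is differentiable with gradient $(G_2'(r),0)$, and $V^+=G_2(x_1)$ along the positive axis. A function $\varphi$ touching $V^+$ from above there thus satisfies
$$L\varphi\ge G_2'(r)^{2-\gamma}G_2''(r)\ge e^{-1/r^2}.$$
This completes (b) and (c).

Finally, for $\tau\ge1/2$,
$$W_{1,\theta}W_{2,r}-W_{1,r}W_{2,\theta}=r^2(a_2\Phi_2'-a_1\Phi_1')+O(r^3)\ge r^2(a_2-a_1)-O(r^3)\ge c\,r^{5/2}.$$
Dividing by $r|\nabla W_1||\nabla W_2|$ gives (d). ∎

## 4. The needles at one scale

For a large integer $k$, let
$$K_k=\Big\{\tfrac1{k+1}\le r\le\tfrac1k,\ \ \min\{\theta,\pi-\theta\}\ge r^4\Big\},$$
$$K_k^*=\Big\{\tfrac1{k+2}<r<\tfrac1{k-1},\ \ \min\{\theta,\pi-\theta\}>r^4/2\Big\}.$$
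We use three parameters:
$$\Lambda=e^{20\sqrt k},\qquad M=\lceil e^{k^{2/3}}\rceil,\qquad \sigma=e^{-k^{3/4}} .$$
In the list $k,\ \Lambda,\ M,\ 1/\sigma,\ e^k$, each term eventually exceeds every fixed power of the preceding one. We write $O^*(X)$ for a quantity bounded in absolute value by $M^CX$, with $C$ independent of $k$. All statements in this section are for sufficiently large $k$.

Put $u=u_k=e^kU_0$ and $v^\pm=v_k^\pm=e^kV^\pm$. The set $K_k^*$ contains the $\Lambda^{-1}$-neighbourhood of $K_k$. On $K_k^*$ we have $s\ge ck^{-5}$, and the Hessians of the $W_i$ are bounded by a power of $k$. So Lemma 6(a) gives, on $K_k^*$,
$$s\ge\Lambda^{-1},\qquad \Lambda^{-1}\le|\nabla u|,|\nabla v^\pm|\le\Lambda,\qquad |D^2u|,|D^2v^\pm|\le\Lambda . \tag{4.1}$$

In the meridian half-plane let $\xi=\nabla u/|\nabla u|$, and let $\nu$ be $\xi$ rotated by $+\pi/2$. Lemma 6(a), (c) and (d) give
$$\Delta_\infty v^\pm\ge\Lambda^{-1},\qquad |\nabla v^\pm\cdot\nu|\ge\Lambda^{-1}\qquad\text{on }K_k^*\cap\{\pm x_1\ge0\}. \tag{4.2}$$

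**Lemma 7.** *There are $f_k,z_k\in C_c^\infty(K_k^*)$ and $w_k\in C_c(K_k^*)$ with the following properties.*

**(a)** *$f_k\ge0$, and $D^Nf_k=O^*(\sigma^{-3N})$ for each fixed $N\ge0$.*

**(b)** *$-\sigma^4\le w_k\le0$, and $w_k<0$ on $K_k$. In the open set $\{w_k<0\}$,*
$$L(u+w_k)\le f_k$$
*in the viscosity sense.*

**(c)** *$z_k=O^*(\sigma^6)$, $\nabla z_k=O^*(\sigma^3)$ and $D^2z_k=O^*(1)$. On $K_k^*\cap\{\pm x_1\ge0\}$,*
$$\langle D^2z_k\nabla v^\pm,\nabla v^\pm\rangle\ge M^{1/2}f_k-M^{-1/2}.$$

*Proof.* We use four lengths $\delta\ll d\ll b\ll\ell$:
$$\delta=M^{-8}\sigma^3,\qquad d=M^{-1}\sigma^3,\qquad b=M^3\sigma^3,\qquad \ell=\sigma^2 .$$

**Step 1. A coloured covering in the meridian half-plane.**
For $p\in K_k$ define affine coordinates and rectangles by
$$t_p(X)=(X-p)\cdot\xi(p),\qquad y_p(X)=(X-p)\cdot\nu(p),$$
$$R_p(l_1,l_2)=\{|t_p|\le l_1,\ |y_p|\le l_2\}.$$
Let $(l_1,l_2)$ be either $(\ell/32,d/32)$ or $(2\ell,2b)$. We claim that
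$$R_p(l_1,l_2)\cap R_{p'}(l_1,l_2)\ne\emptyset\quad\Longrightarrow\quad R_{p'}(l_1,l_2)\subset R_p(4l_1,4l_2). \tag{4.3}$$

Indeed, if the rectangles meet then $|p-p'|\le5\ell$. By (4.1), the frames at $p$ and $p'$ then differ by $O(\Lambda^2\ell)$. Thus on $R_{p'}(l_1,l_2)$,
$$t_p=t_p(p')+t_{p'}+O(\Lambda^2\ell^2),\qquad y_p=y_p(p')+y_{p'}+O(\Lambda^2\ell^2).$$
Here $\Lambda^2\ell^2=o(d)$. Evaluating at a common point gives $|t_p(p')|\le2l_1+o(d)$ and $|y_p(p')|\le2l_2+o(d)$. This proves (4.3).

Choose a maximal family of points $p_j\in K_k$ for which the rectangles $R_{p_j}(\ell/32,d/32)$ are pairwise disjoint. The family is finite. Write $R_j,t_j,y_j,\xi_j,\nu_j$ for the objects attached to $p_j$. By maximality and (4.3),
$$K_k\subset\bigcup_jR_j(\ell/8,d/8). \tag{4.4}$$

By (4.3) and a comparison of areas, each large rectangle $R_j(2\ell,2b)$ meets at most $2^{16}b/d=2^{16}M^4<M^5$ other large rectangles. Colouring greedily, we assign colours $\kappa(j)\in\{1,\dots,M^5\}$ so that distinct large rectangles of the same colour are disjoint.

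**Step 2. Separating the colours by rotation.**
This is the step that uses $n\ge3$. Take a maximal $d/16$-separated subset of $S^{n-2}$, for the Euclidean distance. From each of its points draw a great-circle arc of length $d/64$. On each arc place $M^5$ equally spaced points, one of each colour. Let $S_\kappa$ be the set of points of colour $\kappa$.

Every point of the sphere is within $d/8$ of each $S_\kappa$. Any two of the coloured points are at distance at least $d/(100M^5)\ge10M\delta$. Consequently the smooth functions
$$\eta_\kappa(\omega)=\sum_{\omega'\in S_\kappa}\chi\Big(\frac{|\omega-\omega'|}{M\delta}\Big)$$
take values in $[0,1]$ and have pairwise disjoint supports.

Define
$$\psi_j(x)=\chi(t_j(p)/\ell)\,\eta_{\kappa(j)}(\omega),\qquad \zeta(y)=M^2\sigma^3\,\chi(y/b)\sqrt{y^2+\delta^2},$$
and
$$f_k=M^9\sum_j\chi(y_j/\delta)\,\psi_j,\qquad z_k=\sum_j\zeta(y_j)\,\psi_j .$$
The $j$th terms are supported in $R_j(2\ell,2b)\times\operatorname{supp}\eta_{\kappa(j)}$. By the colouring, these sets are pairwise disjoint compact subsets of $K_k^*$.

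On $K_k^*$, the derivatives of $p$ and $\omega$ of any fixed order are $O^*(1)$. All the cutoffs are at scales at least $\delta$. This proves (a).

**Step 3. Proof of (c).**
For $|y|\le b$ we have $\zeta''=M^2\sigma^3\delta^2(y^2+\delta^2)^{-3/2}$. For $|y|\ge b$ we have $|\zeta''|\le CM^2\sigma^3/b=C/M$. Since $5^{3/2}<12$, it follows that
$$\zeta''(y)\ge\frac{M^{10}}{12}\,\chi(y/\delta)-\frac CM . \tag{4.5}$$
Also, for $N=0,1,2$,
$$\zeta^{(N)}=O^*(\sigma^{6-3N}),\qquad D^N\psi_j=O^*(\sigma^{-3N}).$$
The product rule gives the stated bounds on $z_k$, $\nabla z_k$ and $D^2z_k$.

Let $x\in R_j(2\ell,2b)\times\operatorname{supp}\eta_{\kappa(j)}$ with $\pm x_1\ge0$. Because $v^\pm$ is rotation invariant, the line through $x$ in the direction $\nabla v^\pm(x)$ stays locally in one meridian half-plane. Along this line $\omega$ is constant and $t_j,y_j$ are affine. Since $\zeta'/\ell=O^*(\sigma)$ and $\zeta/\ell^2=O^*(\sigma^2)$, we obtain
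$$\langle D^2z_k\nabla v^\pm,\nabla v^\pm\rangle=\psi_j\,\zeta''(y_j)\,(\nabla v^\pm\cdot\nu_j)^2+O^*(\sigma).$$

We have $|\nu(p)-\nu_j|\le C\Lambda^2\ell$, so (4.1) and (4.2) give $(2\Lambda)^{-1}\le|\nabla v^\pm\cdot\nu_j|\le\Lambda$. By (4.5), the last display is at least
$$\frac{M}{48\Lambda^2}f_k-\frac{C\Lambda^2}{M}-O^*(\sigma)\ \ge\ M^{1/2}f_k-M^{-1/2}.$$
Outside these product sets, $f_k$ and $D^2z_k$ vanish. This proves (c).

**Step 4. Definition of $w_k$.**
For each $j$ and each $\omega'\in S_{\kappa(j)}$, let $P\in\mathbb R^n$ be the point with coordinates $(p_j,\omega')$, and let $E=\nabla u(P)/|\nabla u(P)|\in\mathbb R^n$. Put
$$t=(x-P)\cdot E,\qquad \rho=|x-P-tE|,\qquad T=\{|t|\le\ell,\ \rho\le d\}\subset K_k^* .$$
We call $\{|t|\le\ell/4,\ \rho\le d/4\}$ the *core* of the cylinder $T$.

The cores cover $K_k$. Indeed, let $x=(p,\omega)\in K_k$. By (4.4), choose $j$ with $p\in R_j(\ell/8,d/8)$. Then choose $\omega'\in S_{\kappa(j)}$ with $|\omega-\omega'|\le d/8$. The point $(p,\omega')$ has $|t|\le\ell/8$ and $\rho\le d/8$. It is within $d/8$ of $x$, because $s\le1$.

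Fix a smooth function $J:[0,\infty)\to[0,\infty)$ that is constant near $0$, satisfies $0\le J'\le1$, and has $J(\tau)=\tau$ for $\tau\ge1$. With $\tilde\rho=\delta J(\rho/\delta)$, define on $T$ the smooth function
$$w_T=A(\rho)+\sigma d\Big(\frac{t^2}{\ell^2}-\frac12\Big),\qquad A(\rho)=\sigma\Big(\tilde\rho-\frac{\tilde\rho^2}{4d}\Big).$$
We have $A\ge0$ on $[0,d]$, $A\le\sigma d/4$ on $[0,d/4]$, and $A(d)=3\sigma d/4$. Hence $w_T\ge-\sigma d/2$ on $T$, $w_T<0$ on the core, and $w_T>0$ on $\partial T$.

It follows that
$$w_k(x)=\min\big(\{0\}\cup\{w_T(x):T\ni x\}\big)$$
is continuous and compactly supported in $K_k^*$. It takes values in $[-\sigma^4,0]$ and is negative on $K_k$.

**Step 5. The differential inequality in (b).**
Suppose $w_k(x)<0$. Then $w_k(x)=w_T(x)$ for some cylinder $T$ containing $x$ in its interior, and $w_k\le w_T$ near $x$. So it suffices to show that $L(u+w_T)(x)\le f_k(x)$ classically.

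Let $Y=\nabla(u+w_T)(x)$. Since $|\nabla w_T|\le2\sigma$, we have $(2\Lambda)^{-1}\le|Y|\le2\Lambda$. Since $\nabla u(P)$ is parallel to $E$, the component of $Y$ orthogonal to $E$ is
$$Y^\perp=\nabla[A(\rho)]+O(\Lambda\ell). \tag{4.6}$$
Using $\sigma d/\ell^2=1/M$ and (4.1), we get
$$\Delta_\infty(u+w_T)\le C\Lambda^3+\langle D^2[A(\rho)]\,Y^\perp,Y^\perp\rangle . \tag{4.7}$$

*Case $\delta\le\rho\le d$.* Here $\sigma/2\le A'\le\sigma$ and $A''=-\sigma/(2d)$. Also
$$D^2[A(\rho)]=A''\,\nabla\rho\otimes\nabla\rho+\frac{A'}{\rho}\,\Pi,$$
where $\Pi$ is the orthogonal projection onto $\{E,\nabla\rho\}^\perp$. By (4.6), $Y\cdot\nabla\rho\ge\sigma/4$ and $|\Pi Y|\le C\Lambda\ell$. Therefore
$$\Delta_\infty(u+w_T)\le C\Lambda^3-\frac{\sigma^3}{32d}+\frac{C\Lambda^2\sigma\ell^2}{\delta}=C\Lambda^3-\frac M{32}+C\Lambda^2M^8\sigma^2<0 .$$
Thus $L(u+w_T)(x)<0\le f_k(x)$.

*Case $\rho<\delta$.* Here $|D^2[A(\rho)]|\le C\sigma/\delta$ and $|Y^\perp|\le2\sigma$. By (4.7),
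$$L(u+w_T)(x)\le C\Lambda^2(\Lambda^3+M^8)\le M^9 .$$
It remains to check that $f_k(x)=M^9$. Since $w_T(x)<0$, we have $|t|<\ell/\sqrt2$. The point $P+tE$ has coordinates $(p_j+t\xi_j,\omega')$ and lies within $\delta$ of $x=(p,\omega)$. The map $x\mapsto p$ is $1$-Lipschitz, and $s\ge\Lambda^{-1}$. Hence
$$|t_j(p)|\le\ell,\qquad |y_j(p)|\le\delta,\qquad |\omega-\omega'|\le2\Lambda\delta\le M\delta .$$
So all the cutoffs in the $j$th term of $f_k$ equal $1$ at $x$. This proves (b). ∎

## 5. Proof of Proposition 4

Let $k_0$ be a large integer, to be fixed in Step 3, and set
$$r_1=\frac1{k_0},\qquad r_2=\frac1{k_0-1},\qquad r_3=\frac1{k_0-2}.$$
We require that $r_3<r_0$ and $\overline B_{r_3}\subset\Omega$. Extend $f_k,w_k,z_k$ by zero, and define
$$F=\sum_{k\ge k_0}e^{-mk}f_k,\qquad U_1=U_0+\min_{k\ge k_0}e^{-k}w_k,\qquad V_1=V_0+\sum_{k\ge k_0}e^{-k}z_k .$$
The sets $K_k^*$ are locally finite away from $0$, and $K_i^*$ meets $K_k^*$ only if $|i-k|\le2$.

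For fixed $C$ and $N$, the sequence $e^{-k}M^C\sigma^{-3N}$ is summable in $k$. So by Lemma 7(a), the series for $F$ converges in every $C^N(\mathbb R^n)$. Thus $F$ is smooth and nonnegative, vanishes to infinite order at $0$, and vanishes for $r\ge r_2$.

By Lemma 6(a) and the bounds on $w_k$ and $z_k$,
$$U_1\asymp r^2e^{-1/r},\qquad V_1\asymp r^2e^{-1/r-6/\sqrt r}\qquad(0<r<r_0), \tag{5.1}$$
with constants independent of $k_0$. Setting $U_1(0)=V_1(0)=0$ makes both functions continuous in $B_{r_0}$.

**Step 1. $LU_1\le F$ in $B_{r_1}$.**
Let $0<|x|<r_1$. Suppose first that the minimum defining $U_1(x)$ is negative, attained at the index $k$. Then $U_1\le e^{-k}(u_k+w_k)$, with equality at $x$. Lemma 7(b) and homogeneity give the supersolution condition at $x$ with right-hand side $e^{-mk}f_k(x)\le F(x)$.

If the minimum is zero, then $x$ lies in no $K_k$ with $k\ge k_0$, so it lies in the double horn. Since $U_1\le U_0$ with equality at $x$, Lemma 6(b) applies.

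At the origin, $U_1=o(r^2)$. A test function from below therefore has $\nabla\varphi(0)=0$ and $D^2\varphi(0)\le0$. Hence $L^-\varphi(0)\le0$.

**Step 2. $LV_1\ge F+e^{-1/r^2}$ in $B_{r_0}$.**
The right-hand side is understood to be $0$ at the origin. There, a test function from above has a local minimum, so $L^+\varphi(0)\ge0$.

Let $x\ne0$, and choose the sign so that $\pm x_1\ge0$. Then $V_1\ge V^\pm+\sum_i e^{-i}z_i$, with equality at $x$. Let
$$I=\{i\ge k_0:x\in K_i^*\}.$$
For $i\notin I$, the functions $z_i$ and $f_i$ vanish near $x$. If $I$ is empty, the claim follows from Lemma 6(c).

Otherwise fix $k\in I$, and let $\Lambda,M,\sigma$ be its parameters. Every $i\in I$ has $|i-k|\le2$, so its parameters are within a factor $2$ of these. Put
$$\tilde v=v_k^\pm+\sum_{i\in I}e^{k-i}z_i .$$
We have $\nabla v_k^\pm=e^{k-i}\nabla v_i^\pm$. By (4.1), (4.2) and Lemma 7(c), at $x$,
$$\begin{aligned}
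\Delta_\infty\tilde v&=\Delta_\infty v_k^\pm+\sum_{i\in I}e^{3(k-i)}\langle D^2z_i\nabla v_i^\pm,\nabla v_i^\pm\rangle+O^*(\sigma^3)\\
&\ge\Lambda^{-1}+cM^{1/2}\sum_{i\in I}f_i-CM^{-1/2}-O^*(\sigma^3)\\
&\ge(2\Lambda)^{-1}+cM^{1/2}\sum_{i\in I}f_i .
\end{aligned}$$
In the last line, the strict margin obtained from (1.2) absorbs the errors caused by the needles.

Since $0<|\nabla\tilde v|\le2\Lambda$ and $M^{1/2}\Lambda^{-2}\to\infty$, it follows that
$$L\tilde v\ge(2\Lambda)^{-3}+e^6\sum_{i\in I}f_i .$$
Multiply by $e^{-mk}$. We have $m|i-k|\le6$ for $i\in I$, and
$$e^{-mk}(2\Lambda)^{-3}\ge e^{-(k-1)^2}\ge e^{-1/r^2}.$$
Hence $L(e^{-k}\tilde v)\ge e^{-1/r^2}+F$ at $x$, as required.

**Step 3. Extension to $\Omega$.**
Put
$$b_0=\tfrac12\min_{r=r_1}U_1,\qquad a_0=\max_{r\le r_3}V_1,\qquad Q(x)=2a_0\,\frac{r^2-r_2^2}{r_3^2-r_2^2}.$$
By (5.1),
$$b_0\ge ck_0^{-2}e^{-k_0},\qquad a_0\le Ce^{-k_0-6\sqrt{k_0}} .$$
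Define
$$U_2=\begin{cases}\min\{U_1,b_0\},&r<r_1,\\ b_0,&r\ge r_1,\end{cases}\qquad
V_2=\begin{cases}\max\{V_1,Q\},&r<r_3,\\ Q,&r\ge r_3.\end{cases}$$

The function $U_2$ equals $b_0$ near $r=r_1$. Constants are supersolutions because $F\ge0$. So $U_2$ is continuous and satisfies $LU_2\le F$ in $\mathbb R^n$.

The function $V_2$ equals $Q$ near $r=r_3$, so it is continuous. It is positive away from $0$. For $r\le r_2$ we have $Q<V_1$. For $r\ge r_2$ we have $F=0$ and $LQ\ge c_0$, for some $c_0\in(0,1]$ depending on $k_0$. Therefore
$$LV_2\ge F+c_0e^{-1/r^2}\quad\text{in }\mathbb R^n .$$

Since $r_3^2-r_2^2\ge ck_0^{-3}$, we have
$$V_2\le C_\Omega\,k_0^3\,e^{-k_0-6\sqrt{k_0}}\quad\text{on }\overline\Omega,$$
with $C_\Omega$ independent of $k_0$. Using this and (5.1), fix $k_0$ so large that
$$2V_2\le\frac\alpha\beta\,b_0\ \text{ on }\overline\Omega,\qquad 2V_1\le U_1\ \text{ on }\overline B_{r_1}.$$
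Then $2V_2\le U_2$ on $\overline\Omega$.

Finally, with $\mu=\beta/b_0$, set
$$U=\mu U_2,\qquad V=2\mu V_2,\qquad f=\mu^m\big(F+c_0e^{-1/r^2}\big).$$
By homogeneity, $LU\le f$ and $LV\ge2^mf\ge2f$. Properties 1, 3 and 4 of Proposition 4 hold by construction. This proves Proposition 4, and with it Theorem 1 and both corollaries. ∎
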